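\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[A quadratic Waring's problem with congruence conditions]{A polynomial bound for a quadratic Waring's problem with congruence conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{Primary 11E12, 11E25}
\keywords{Waring's problem, Sums of squares, Quadratic polynomials}

\begin{abstract}
Let $g_\Delta(n)$ be the number of odd squares needed to represent all those complete quadratic polynomials in $n$ variables that are sums of odd squares. D.~Kim bounded $g_\Delta(n)$ by an exponential of $\sqrt n$. We give a short elementary proof of the stronger bound $g_\Delta(n)=O(n^4)$, which also applies to the $g$-invariants of $\Z$. We also recover Kim's values of $g_\Delta(n)$ for $n\le 4$ without machine computation.
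\end{abstract}

\maketitle

\section{Introduction}

By Lagrange's theorem, four squares suffice to represent any positive integer. Mordell \cite{M1} and Ko \cite{Ko} asked the same question for quadratic forms, and showed that $n+3$ squares of integral linear forms suffice for a positive definite integral form in $n\le5$ variables. In six variables there is a form that is not a sum of squares at all \cite{M2}. One therefore restricts attention to the forms in $n$ variables that are sums of squares, and writes $g_\Z(n)$ for the number of squares needed to represent them all.

The first explicit upper bound for $g_\Z(n)$ is due to Icaza \cite{I}. It was lowered to $O(3^{n/2}n\log n)$ by M.-H.~Kim and Oh \cite{KO}, and then to $O(e^{(4+2\sqrt2+\varepsilon)\sqrt n})$ by Beli, Chan, Icaza and Liu \cite{BCIL}.

D.~Kim \cite{Kim} introduced the following version of the problem, in which the squares must be odd. A quadratic polynomial in $x=(x_1,\dots,x_n)$ is \emph{complete} if it has the shape $f(x)=Q(x+w)$, with $Q$ a positive definite rational quadratic form and $w\in\Q^n$. It is \emph{represented} by
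\[
\Delta_r(y)=(2y_1+1)^2+\cdots+(2y_r+1)^2
\]
if $f(x)=\Delta_r(xT+c)$ for some $T\in M_{n\times r}(\Z)$ and $c\in\Z^r$. Let $r(f)$ be the least such $r$, when there is one, and let $g_\Delta(n)$ be the supremum of $r(f)$ over the complete polynomials in $n$ variables for which it is defined. The main theorem of \cite{Kim} extends the bound of \cite{BCIL} to $g_\Delta(n)$. We prove it in the following stronger form.

\begin{thm}\label{thm1}
For every positive integer $n$ we have $g_\Delta(n)\le 10^7n^4$. In particular,
$g_\Delta(n)=O\bigl(e^{(4+2\sqrt2+\varepsilon)\sqrt n}\bigr)$ for every $\varepsilon>0$.
\end{thm}

We also give a short proof of the second theorem of \cite{Kim}, which was obtained there by a computer-assisted analysis of Minkowski reduced forms.

\begin{thm}[Kim]\label{thm2}
The values of $g_\Delta(n)$ for $n=1,2,3,4$ are $10,12,13,14$, respectively.
\end{thm}

The proof of Theorem \ref{thm1} also gives $g_\Z(n)\le10^7n^4$ (Remark \ref{gz}). We know of no earlier polynomial bound for either invariant, and we have not tried to optimize ours.

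The arguments of \cite{BCIL} and \cite{Kim} approximate a whole Gram matrix at once and split the error into pieces of small rank. They need the balanced HKZ reduction, which controls a triangular matrix together with its inverse. In \cite{Kim} the pieces are then treated by a local-global principle for cosets and by $2$-adic computations. We instead complete the square over $\Z$, one variable at a time, and dispose of the parity condition by the identity $2a^2+2b^2=(a+b)^2+(a-b)^2$. The only arithmetic result used for Theorem \ref{thm1} is Lagrange's theorem.

Several ingredients come from earlier work. The division into a large case, treated directly, and a small case, treated by induction on the rank, follows \cite{BCIL,Kim}. The basis in Lemma \ref{basis} is essentially the reciprocal Korkin--Zolotarev basis of Lagarias, Lenstra and Schnorr \cite{LLS}, and our successive roundings follow Babai's nearest plane method \cite{B}. Ducas, Galbraith, Prest and Yu \cite{DGPY} combined the powers of a base with the four-square theorem to write certain well-conditioned integral matrices as $AA^t$ with $A$ integral; Lemma \ref{digits} is a variant of their device. Lemma \ref{eight} uses a form of Kneser's neighbor construction \cite{Kn}.

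Section \ref{geom} restates the problem in terms of lattices and settles the case $n=1$. Three lemmas are proved in Section \ref{lemmas}, and Theorem \ref{thm1} is deduced from them in Section \ref{upper}. Section \ref{exact}, which is independent of Sections \ref{lemmas} and \ref{upper}, contains the proof of Theorem \ref{thm2}.

\section{Geometric form of the problem}\label{geom}

A \emph{lattice} is a free $\Z$-module $K$ of finite rank with a positive definite rational quadratic form $Q$, which we extend to $\R K$. The bilinear form $B$ is normalized by $B(x,x)=Q(x)$, and a quadratic form is \emph{integral} if its Gram matrix has integer entries. We write $K^*$ for the group of linear forms taking integer values on $K$. Inequalities between quadratic forms are meant pointwise on $\R K$.

Fix $u\in K$. We call $\ell\in K^*$ \emph{odd} or \emph{even} according to the parity of $\ell(u)$, and we call the square of an odd form an \emph{odd square}. Let $\mathcal K_n$ be the set of pairs $(K,u)$ of rank $n$ for which $Q$ is a sum of odd squares, and let $g(K,u)$ be the least number of terms in such a sum. The next two propositions correspond to results in \cite[Section 3]{Kim}.

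\begin{prop}\label{corr}
We have $g_\Delta(n)=\sup\{g(K,u):(K,u)\in\mathcal K_n\}$.
\end{prop}

\begin{proof}
Write a complete polynomial as $f(x)=4Q(x+w)$, and put $u=2w$ and $K=\Z^n+\Z u$. A representation of $f$ by $\Delta_r$ is an identity
\[
f(x)=\sum_{k=1}^r(2\ell_k(x)+m_k)^2,
\]
where the linear forms $\ell_k$ have integer coefficients and the $m_k$ are odd integers. Setting $x=-w$ gives $m_k=\ell_k(u)$. So the $\ell_k$ are odd forms on $K$, and comparing quadratic parts gives $Q=\sum\ell_k^2$. Conversely, any such expression for $Q$ yields the identity with $m_k=\ell_k(u)$. Hence $r(f)=g(K,u)$. Every pair $(K,u)$ arises in this way: identify $K$ with $\Z^n$ and take $w=u/2$.
\end{proof}

\begin{prop}\label{one}
We have $g_\Delta(1)=10$.
\end{prop}

\begin{proof}
If $(K,u)\in\mathcal K_1$, the odd forms are the odd multiples of the coordinate, so the question concerns squares of odd integers. A sum of eleven of these is $3$ modulo $8$. By the three-square theorem it is a sum of three squares, which are necessarily odd. Thus a shortest sum has at most ten terms. Since $42\equiv2\pmod 8$ and $42$ is not a sum of two squares, it needs ten.
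\end{proof}

\section{Lemmas}\label{lemmas}

Let $d_1,\dots,d_n$ be a basis of a lattice $K$, with coordinates $x_1,\dots,x_n$, and put $K_i=\Z d_1+\cdots+\Z d_i$. Completing squares gives
\[
Q=h_1y_1^2+\cdots+h_ny_n^2,\qquad y_i=x_i+\sum_{j>i}\mu_{ij}x_j.
\]
Here $h_i$ is the minimum of $Q$ on $d_i+\R K_{i-1}$. Hence, if $Q'$ is another form, with coefficients $h_i'$ in the same basis, and $c>0$, then
\begin{equation}\label{mono}
cQ\le Q'\le Q\quad\Longrightarrow\quad ch_i\le h_i'\le h_i\ \text{ for all }i.
\end{equation}
For a linear form $\ell=\sum c_jy_j$, let $\|\ell\|_i^2$ be the maximum of $\ell^2/Q$ on $\R K_i\setminus\{0\}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{norm}
\|\ell\|_i^2=\sum_{j\le i}c_j^2/h_j.
\end{equation}

\begin{lem}\label{basis}
Every lattice $K$ of rank $n$ has a basis with the following properties.
\begin{enumerate}
\item[(i)] $h_{i-1}\le\frac43h_i$ for $2\le i\le n$.
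\item[(ii)] If $Q=\sum_k\ell_k^2$ with $\ell_k\in K^*$, then for each $i$ at most $ih_i$ of the $\ell_k$ are nonzero on $K_i$.
\end{enumerate}
\end{lem}

\begin{proof}
We choose the basis downwards, starting from $K_n=K$. Given $K_i$, take a nonzero form in $K_i^*$ of least norm $\|\cdot\|_i$. By minimality it maps $K_i$ onto $\Z$. Let $K_{i-1}$ be its kernel, and let $d_i\in K_i$ be a vector at which it equals $1$. In the resulting basis this form is the restriction of $x_i$, and $x_i=y_i$ on $K_i$. Therefore
\begin{equation}\label{short}
\|\ell\|_i^2\ge1/h_i\quad\text{for every $\ell\in K^*$ that is nonzero on $K_i$.}
\end{equation}

For a suitable integer $m$, the form $x_{i-1}+mx_i$ agrees on $K_i$ with $y_{i-1}+cy_i$, where $|c|\le\frac12$. So $1/h_i\le1/h_{i-1}+1/(4h_i)$, which is (i).

For (ii), write $\ell_k=\sum_jc_{kj}y_j$. Comparing coefficients of $y_j^2$ gives $\sum_kc_{kj}^2=h_j$. Hence $\sum_k\|\ell_k\|_i^2=i$ by \eqref{norm}, and (ii) follows from \eqref{short}.
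\end{proof}

The next lemma writes an integer as $t\cdot t$ in such a way that real vectors can be rounded, with a small error, without changing their product with $t$.

\begin{lem}\label{digits}
Let $a$ and $n$ be positive integers. There are $s\le n+4$ and $t\in\Z^s$ with $t\cdot t=a$ such that, for every $\xi\in\R^s$ with $\xi\cdot t\in\Z$, some $\delta\in\R^s$ satisfies
\[
\xi+\delta\in\Z^s,\qquad \delta\cdot t=0,\qquad |\delta|^2\le100\,n\,a^{1/n}.
\]
\end{lem}

\begin{proof}
Put $\beta=\lfloor a^{1/(2n)}\rfloor+1$, so that $2\le\beta\le2a^{1/(2n)}$ and $a<\beta^{2n}$. Let $k$ be the largest integer with $1+\beta^2+\cdots+\beta^{2k-2}\le a$. Then $1\le k\le n$, and $a$ exceeds this sum by less than $\beta^{2k}$. By Lagrange's theorem, $a=t\cdot t$ for a vector
\[
t=(1,\beta,\dots,\beta^{k-1},c_1,c_2,c_3,c_4)\in\Z^{k+4},\qquad 0\le c_i<\beta^k.
\]

Let $\theta$ be the vector of fractional parts of $\xi$. Then $\theta\cdot t$ is an integer in $[0,5\beta^k)$. Expanding it in base $\beta$, with an oversized leading digit, we get $\theta\cdot t=z\cdot t$ for an integer vector
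\[
z=(z_1,\dots,z_k,0,0,0,0),\qquad 0\le z_j<\beta\ \ (j<k),\qquad 0\le z_k<5\beta.
\]
The vector $\delta=z-\theta$ has the first two properties, and
\[
|\delta|^2\le(k-1)\beta^2+(5\beta-1)^2+4\le25n\beta^2\le100\,n\,a^{1/n}.\qedhere
\]
\end{proof}

We can now complete the square over $\Z$.

\begin{lem}\label{square}
Let $1\le m\le n$, and let $K$ be a lattice of rank $m$ with $Q$ integral. Suppose that, in some basis,
\begin{equation}\label{hyp}
h_j\ge100\,n\,m^2\,h_i^{1/n}\qquad\text{for } 1\le i<j\le m.
\end{equation}
Then $Q$ is a sum of at most $m(n+4)$ squares of forms in $K^*$.
\end{lem}

\begin{proof}
We fix $n$ and use induction on $m$. The case $m=1$ is Lagrange's theorem. Let $m\ge2$, and take $t\in\Z^s$ from Lemma \ref{digits} for the integer $a=h_1=Q(d_1)$. We construct a linear map
\[
\sigma=y_1t+y_2\delta_2+\cdots+y_m\delta_m\colon\ \R K\longrightarrow\R^s
\]
with $\sigma(K)\subseteq\Z^s$, $\delta_j\cdot t=0$ and $|\delta_j|^2\le100nh_1^{1/n}$. Note that $\sigma(d_1)=t$. If $\delta_2,\dots,\delta_{j-1}$ have been chosen, then $\sigma(d_j)=\xi+\delta_j$, where
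\[
\xi=y_1(d_j)t+\sum_{2\le i<j}y_i(d_j)\delta_i,\qquad
\xi\cdot t=h_1y_1(d_j)=B(d_1,d_j)\in\Z.
\]
So Lemma \ref{digits} provides $\delta_j$.

Now $|\sigma|^2$ is a sum of $s\le n+4$ squares of forms in $K^*$, and $Q'=Q-|\sigma|^2$ is integral. Put $Q_1=\sum_{j\ge2}h_jy_j^2$. Since the $\delta_j$ are orthogonal to $t$,
\[
Q'=Q_1-\Bigl|\sum_{j\ge2}y_j\delta_j\Bigr|^2,
\]
which involves only $x_2,\dots,x_m$. The Cauchy--Schwarz inequality and \eqref{hyp} give
\[
\Bigl|\sum_{j\ge2}y_j\delta_j\Bigr|^2\le\Bigl(\sum_{j\ge2}\frac{|\delta_j|^2}{h_j}\Bigr)Q_1\le\frac1mQ_1.
\]
Thus $(1-\frac1m)Q_1\le Q'\le Q_1$, and $Q'$ is positive definite in $x_2,\dots,x_m$. By \eqref{mono}, its coefficients $h_2',\dots,h_m'$ satisfy
\[
h_j'\ge\Bigl(1-\frac1m\Bigr)h_j\ge100\,n\,(m-1)^2(h_i')^{1/n}\qquad(2\le i<j\le m).
\]
The induction hypothesis applies to $Q'$ and finishes the proof.
\end{proof}

\section{Upper bound for $g_\Delta(n)$}\label{upper}

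Throughout this section $C=10^7$, and each lattice is given a basis as in Lemma~\ref{basis}. We first treat the lattices for which all the $h_i$ are large.

\begin{prop}\label{large}
Let $(K,u)\in\mathcal K_n$. If $h_i\ge Cn^3$ for every $i$, then $g(K,u)\le21n^2$.
\end{prop}

\begin{proof}
Suppose $i<j$, so that $n\ge2$. Since $n^3\le3^n$, we have $(Cn^3)^{1/n}\le3\sqrt C$, and hence $h_j^{1-1/n}\ge\frac13\sqrt C\,n^3\ge1000n^3$. Lemma \ref{basis}(i) gives $h_j^{1/n}\ge\frac34h_i^{1/n}$. Multiplying, we obtain
\begin{equation}\label{gap}
h_j\ge750\,n^3h_i^{1/n}\qquad\text{for } 1\le i<j\le n.
\end{equation}

Write $Q=\sum_k\ell_k^2$ with the $\ell_k$ odd. Subtracting suitable even multiples of $x_1,\dots,x_n$ from $\ell_k$, in this order, we reach a form $\lambda_k\in\ell_k+2K^*$ whose coefficients with respect to $y_1,\dots,y_n$ lie in $[-1,1]$. Each $\lambda_k$ is odd, and $\lambda_k^2\le Q/(Cn^2)$ by \eqref{norm}.

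The Gram matrices of $Q$ and $\sum_k\lambda_k^2$ are congruent modulo $2$. As the $n\times n$ matrices over $\mathbb F_2$ form a space of dimension $n^2$, the congruence still holds with the sum restricted to some set $S$ of at most $n^2$ indices. Put $R=5n^2$ and $\lambda=\lambda_1$. Then
\[
Q=\sum_{k\in S}\lambda_k^2+2R\lambda^2+2Q'
\]
with $Q'$ integral. The first two terms on the right add up to at most $11Q/C$, so $\frac14Q\le Q'\le Q$. By \eqref{mono} and \eqref{gap}, the form $Q'$ satisfies \eqref{hyp} with $m=n$. Since $n(n+4)\le R$, Lemma \ref{square} gives $Q'=b_1^2+\cdots+b_R^2$ with $b_j\in K^*$, some possibly zero. Therefore
\[
Q=\sum_{k\in S}\lambda_k^2+\sum_{j=1}^R(2\lambda^2+2b_j^2).
\]
If $b_j$ is odd, then $2\lambda^2+2b_j^2$ is a sum of four odd squares. If $b_j$ is even, it equals $(\lambda+b_j)^2+(\lambda-b_j)^2$, a sum of two odd squares. Hence $g(K,u)\le n^2+4R=21n^2$.
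\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{corr}, we must show that $g(K,u)\le Cn^4$ for $(K,u)\in\mathcal K_n$. Assume this for all smaller ranks. By Proposition \ref{large}, we may suppose that $h_i<Cn^3$ for some $i$.

Write $Q=\sum_k\ell_k^2$ with the $\ell_k$ odd. By Lemma \ref{basis}(ii), at most $Cin^3$ of these forms are nonzero on $K_i$, and we keep them. The others, if there are any, have a common kernel $N\supseteq K_i$ in $K$. They induce forms on the free module $K/N$ that are odd with respect to $u+N$, and the sum of their squares is positive definite there. As $K/N$ has rank at most $n-i$, the induction hypothesis rewrites this sum with at most $C(n-i)^4$ odd squares. Pulling these back to $K$, we get
\[
g(K,u)\le Cin^3+C(n-i)^4\le Cn^4.\qedhere
\]
\end{proof}

\begin{rmk}\label{gz}
The same induction, with the word ``odd'' deleted, proves $g_\Z(n)\le Cn^4$. In place of Proposition \ref{large}, one uses \eqref{gap} to apply Lemma \ref{square} directly to $Q$.
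\end{rmk}

\section{Exact value of $g_\Delta(n)$ for $2\le n\le4$}\label{exact}

Besides Witt's cancellation theorem, this section uses three classical facts.
\begin{enumerate}
\item[(a)] A positive definite quadratic space over $\Q$ of dimension at least $4$ represents every positive rational number \cite[Chapter IV]{S}.
\item[(b)] The number $7$ is not a sum of three rational squares \cite[Chapter IV]{S}.
\item[(c)] A positive definite unimodular integral lattice of rank at most $7$ has an orthonormal basis \cite{Kn}.
\end{enumerate}
The following lemma plays the role that the three-square theorem had in Proposition~\ref{one}.

\begin{lem}\label{eight}
Let $K$ have rank $n\le4$, and let $u\in K$. Every sum of $n+11$ odd squares on $K$ is a sum of $n+3$ odd squares.
\end{lem}

\begin{proof}
Let $\ell_1,\dots,\ell_{n+11}$ be odd forms. Put $I=\Z^{n+11}$, $\sigma=(\ell_1,\dots,\ell_{n+11})\colon K\to I$ and $w=\sigma(u)$. All coordinates of $w$ are odd, so
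\begin{equation}\label{char}
v\cdot v\equiv v\cdot w\pmod2
\end{equation}
for $v\in I$. The orthogonal complement of $\sigma(K)$ in $\Q I$ has dimension at least $11$. By (a), applied eight times, it contains eight orthonormal vectors. Hence it contains a copy $E$ of the even unimodular lattice $E_8\subset\Q^8$. Define
\[
I_0=\{v\in I: v\cdot E\subseteq\Z\},\qquad L=I_0+E.
\]
Then $L$ is integral and contains $\sigma(K)$.

We claim that $L$ is unimodular. Since $I_0$ is the dual of $I+E$, a vector in the dual of $L$ can be written as $v+e$ with $v\in I$ and $e\in E$. Both $v+e$ and $e$ have integer products with $E$, so $v\in I_0$ and $v+e\in L$. This proves the claim. Moreover, \eqref{char} holds on $I_0$, and it holds on $E$ because $E$ is even and orthogonal to $w$. Both sides are additive modulo $2$, so it holds on all of $L$.

As $E$ is unimodular, $L=E\perp M$, where $M$ is unimodular of rank $n+3\le7$ and contains $\sigma(K)$. By (c), $M$ has an orthonormal basis $f_1,\dots,f_{n+3}$. The forms $\ell_j'(x)=\sigma(x)\cdot f_j$ belong to $K^*$ and satisfy $\sum_j(\ell_j')^2=|\sigma|^2=\sum_k\ell_k^2$. They are odd, since $w\cdot f_j\equiv f_j\cdot f_j=1\pmod 2$ by \eqref{char}.
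\end{proof}

As in \cite{Kim}, the lower bound comes from a congruence modulo $8$ and an obstruction over $\Q$. One family of examples covers all ranks.

\begin{prop}\label{lower}
We have $g_\Delta(n)\ge n+10$ for every $n\ge2$.
\end{prop}

\begin{proof}
Take $K=\Z^n$, $u=(1,\dots,1)$ and
\[
Q=x_1^2+\cdots+x_{n-2}^2+4x_{n-1}^2+112x_n^2.
\]
Each $x_i$ is odd, so $(K,u)\in\mathcal K_n$. If $Q$ is a sum of $r$ odd squares, then evaluating at $u$ gives $r\equiv n+114\equiv n+2\pmod8$. Suppose that $r<n+10$. Then $r\le n+2$, and the space $\Q K\cong\langle1,\dots,1,7\rangle$ embeds in the standard space $\Q^{n+2}$. Cancelling $n-1$ copies of $\langle1\rangle$, we find that $7$ is a sum of three rational squares, contrary to (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The case $n=1$ is Proposition \ref{one}. Let $2\le n\le4$ and $(K,u)\in\mathcal K_n$. If an expression of $Q$ as a sum of odd squares has at least $n+11$ terms, Lemma \ref{eight} replaces $n+11$ of them by $n+3$. So a shortest expression has at most $n+10$ terms. Together with Propositions \ref{corr} and \ref{lower}, this gives $g_\Delta(n)=n+10$.
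\end{proof}

\begin{rmk}
For $n=5$ the lattice $M$ in Lemma \ref{eight} has rank $8$ and may be isometric to $E_8$, so the argument stops. This agrees with Kim's example \cite{Kim} showing that $g_\Delta(5)\ge16$.
\end{rmk}

\end{document}
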